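\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Zd}{\Z^d}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Universality of mean-field behaviour\\
for lattice trees and lattice animals\\
in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that there is an absolute constant $d_0$ such that, for $d\ge d_0$,
lattice trees and lattice (bond) animals have mean-field behaviour on every
Cayley graph of $\Zd$, and more generally for every summable choice of bond
weights whose support has full rank. The critical one-point function is
finite, the square condition holds, and the susceptibility diverges with
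exponent $\gamma=\frac12$. Earlier proofs of these facts require the model to
be a small perturbation of branching random walk. The proof given here does
not. It is elementary, and uses neither the lace expansion nor an infrared
bound.
\end{abstract}

\section{The main result}

Let $J:\Zd\to[0,\infty)$ satisfy $J(0)=0$, $J(x)=J(-x)$ and
$|J|=\sum_xJ(x)<\infty$. We call $J$ \emph{admissible} if, in addition, its
support spans $\mathbb{R}^d$. A \emph{bond} is a pair $\{x,y\}$ with
$J(y-x)>0$. The indicator function of any finite symmetric generating set of
$\Zd$ is admissible, so the nearest-neighbour and spread-out graphs are
special cases.

A \emph{lattice animal} is a finite connected graph whose vertices lie in
$\Zd$ and whose edges are bonds. A \emph{lattice tree} is an animal with no
cycle. A single vertex counts as both. We treat the two models together, and
the word \emph{cluster} means either tree throughout or animal throughout.
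A cluster $T$ has $|T|$ vertices and $\|T\|$ bonds, and its weight is
\[
 w(T)=\prod_{\{x,y\}\in T}zJ(y-x).
\]
The \emph{two-point function}, the \emph{one-point function} and the
\emph{susceptibility} are
\begin{equation}
 G_z(x)=\sum_{T\ni0,x}w(T),\qquad
 g(z)=G_z(0)=\sum_{n=0}^\infty t_nz^n,\qquad
 \chi(z)=\sum_{x}G_z(x).
\end{equation}
When $J$ is an indicator function, $t_n$ counts the $n$-bond clusters that
contain the origin. The \emph{growth constant} is $\tau=\lim_nt_n^{1/n}$, and
the critical point is $z_c=1/\tau$.

It is predicted \cite{LI79} that the critical exponents take their mean-field
values when $d>8$, whatever the lattice. In particular, $\chi(z)$ should
diverge like $(z_c-z)^{-1/2}$, and $t_n$ should be of order $\tau^nn^{-3/2}$.
Our main result shows that there is a dimension above which the choice of
lattice is indeed irrelevant. The symbol $\asymp$ means that the ratio of the
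two sides lies between positive constants, which may depend on $d$ and $J$.

\begin{theorem}
\label{thm:1}
Let $d\ge d_0=10^6$, and let $J$ be any admissible function. For lattice trees
and for lattice animals,
\begin{equation}
\label{l43}
 \sum_{x\in\Zd}G_{z_c}(x)^{4/3}<\infty .
\end{equation}
In particular $g(z_c)<\infty$, and the square condition
$G_{z_c}^{*4}(0)<\infty$ holds. Moreover, for $0\le z<z_c$ and $n\ge1$,
\begin{equation}
\label{gamma}
 \chi(z)\asymp(z_c-z)^{-1/2}
 \qquad\text{and}\qquad
 \sum_{m\ge n}t_m\tau^{-m}\asymp n^{-1/2}.
\end{equation}
\end{theorem}

The point of the theorem is that $d_0$ does not depend on $J$. Its value has
not been optimised. The method does not reach the predicted threshold $d>8$,
and it does not lower the dimension known to suffice for the nearest-neighbour
model.

Hara and Slade \cite{HS90} used the lace expansion to prove the square
condition for the nearest-neighbour model in sufficiently high dimensions, and
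for sufficiently spread-out models when $d>8$. For trees in these settings they
also found the asymptotics of $t_n$ \cite{HS92}. Their bound on $g(z_c)$ is an
input to the work of Mej\'ia Miranda and Slade \cite{MS11}, who showed that
$g(z_c)\to\ee$ as the degree of either graph grows. Fitzner and van der Hofstad
\cite{FH21} treated the nearest-neighbour model, with computer assistance, for
$d\ge16$ (trees) and $d\ge17$ (animals). Recently Duminil-Copin, Markar, Panis
and Slade \cite{DMPS26} gave a proof for sufficiently spread-out trees that
avoids the lace expansion.

Each of these proofs needs a certain Feynman diagram to be small, so that the
model stays close to branching random walk at all scales. A large dimension
does not ensure this. For example, fix $d$, and give weight $1$ to the
nearest-neighbour bonds in the first direction and weight $\delta$ to the other
nearest-neighbour bonds. Decomposing a tree along its maximal segment through
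the origin in the first direction gives the coefficientwise bound
$g\le\sum_{m\ge1}mz^{m-1}(1+\delta zg)^{2dm}$. Hence any $z<1$ is at most $z_c$
once $\delta$ is small, and then $g(z_c)\ge(1-z)^{-2}$. So $g(z_c)\to\infty$ as
$\delta\to0$, whereas the mean-field value is $\ee$. Theorem~\ref{thm:1}
applies for every $\delta>0$. We know of no earlier dimension in which
mean-field behaviour had been proved for all generating sets of $\Zd$.

Several ingredients of the proof are borrowed. Tree-graph bounds go back to
\cite{AN84}, and the lower bound on $\chi$ in \eqref{gamma} to \cite{BFG86}.
Tasaki and Hara \cite{TH87} derived $\gamma=\frac12$ from the square condition.
We reprove these facts in the form needed here. Madras \cite{Madr95} joined
clusters by sliding one along a line, and counted the lines with the
Loomis--Whitney inequality. The idea of separating independent clusters by a
cluster whose endpoint is very widely dispersed, in comparison with its cost,
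is taken from the recent work \cite{OAI26} on percolation on nonamenable
graphs. There the dispersion comes from a spectral gap, which $\Zd$ lacks. Our
main task is to produce it in another way.

\section{Main steps in the proof}

Throughout, $d\ge10^6$ and $J$ are fixed, and $c,C$ denote positive constants
that depend only on them. We write $\sum_{[T]}$ for a sum over clusters modulo
translation, and define
\begin{equation}
 \chi_m(z)=\sum_{[T]}|T|^m\,w(T),
\end{equation}
so that $g=\chi_1$ and $\chi=\chi_2$. We set
\begin{equation}
 z=z_c\ee^{-\eps},\qquad N=N(\eps)=\eps^{-1}(\log\eps^{-1})^2,
\end{equation}
with $\eps>0$ small. Thus $z\,d/dz=-d/d\eps$. A vertex $v$ is a \emph{centre}
for $x_1,x_2,x_3$ in $T$ if $T$ contains three bond-disjoint paths, possibly of
length zero, from $v$ to $x_1,x_2,x_3$. Any three vertices of a cluster have a
centre, as one sees from a spanning tree.

The proof has three ingredients. The first collects standard facts.

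\begin{lemma}
\label{lem:basic}
\begin{enumerate}
\item[(i)] The growth constant exists in $(0,\infty)$, and $\chi\le C\eps^{-3}$.
The contribution to $\chi_3$ from clusters with $|T|>N$ tends to zero as
$\eps\to0$.
\item[(ii)] For $m=1,2$, we have
$\frac12(\chi_{m+1}-1)\le z\chi_m'\le C\chi_{m+1}$.
\item[(iii)] If $v$ is a centre for $x_1,x_2,x_3$ in $T$, then $T$ is a union of
bond-disjoint clusters $A_1,A_2,A_3$ with $v,x_i\in A_i$. The total weight of
all such $T$ is therefore at most $\prod_iG_z(x_i-v)$.
\item[(iv)] $\chi\ge c\eps^{-1/2}$.
\end{enumerate}
\end{lemma}

The second ingredient is the heart of the matter. Its exponents are not sharp,
but it holds for sets $S$ of any shape.

\begin{prop}
\label{prop:rough}
For all sufficiently small $\eps$,
\begin{equation}
\label{rough1}
 \chi(z)\le C\eps^{-3/5},
\end{equation}
and, for every $S\subset\Zd$ with $|S|\le\eps^{-3}$,
\begin{equation}
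\label{rough2}
 \sum_{x\in S}G_z(x)\le\eps^{-1/10}.
\end{equation}
\end{prop}

The third is a version of the result of \cite{TH87}.

\begin{prop}
\label{prop:square}
If \eqref{l43} holds, then $\chi_3\ge c\chi^3$ for all sufficiently small
$\eps$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:1}]
Let $q$ be a power of $2$, and let $G^{(q)}$ be the contribution to $G_{z_c}$
from clusters with $q\le\|T\|<2q$. Each $G^{(q)}$ is summable. For large $q$,
take $\eps=1/q$, so that $G^{(q)}\le\ee^2G_z$. By \eqref{rough1} and
Lemma~\ref{lem:basic}(ii),
\[
 \sum_xG^{(q)}(x)\le Cq^{3/5},\qquad
 \sup_xG^{(q)}(x)=G^{(q)}(0)\le\ee^2q^{-1}zg'(z)\le Cq^{-2/5}.
\]
The set $S=\{x:G^{(q)}(x)>q^{-2}\}$ has at most $Cq^{13/5}\le q^3$ elements.
We sum separately over $S$ and its complement, and use \eqref{rough2}, to get
\[
 \sum_xG^{(q)}(x)^{4/3}
 \le Cq^{1/10}q^{-2/15}+Cq^{3/5}q^{-2/3}\le Cq^{-1/30}.
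\]
Minkowski's inequality now gives \eqref{l43}. By Young's inequality,
$G_{z_c}*G_{z_c}\in\ell^2$, and this is the square condition.

By Proposition~\ref{prop:square} and Lemma~\ref{lem:basic}(ii,iv), we have
$z\chi'\ge c\chi^3$ for small $\eps$. Equivalently,
$d(\chi^{-2})/d\eps\ge c$, and so $\chi\le C\eps^{-1/2}$. With
Lemma~\ref{lem:basic}(iv), this proves the first part of \eqref{gamma}.

For the second part, let $R(n)=\sum_{m\ge n}t_m\tau^{-m}$. Since
$zg'\asymp\chi$ near $z_c$, we have $g(z_c)-g(z)\asymp\eps^{1/2}$. For
$\eps=1/n$, this says that
\[
 \sum_{m=1}^nR(m)=\sum_{m\ge1}t_m\tau^{-m}\min\{m,n\}\asymp n^{1/2}.
\]
As $R$ is decreasing, $R(n)\le Cn^{-1/2}$. Also,
$c(an)^{1/2}\le Cn^{1/2}+anR(n)$ for every integer $a\ge1$. A large fixed $a$
gives $R(n)\ge cn^{-1/2}$.
\end{proof}

To prove Proposition~\ref{prop:rough}, we first construct a family of small
clusters, called connectors, whose two ends have a very widely spread relative
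position. We then attach independent large clusters to a connector. They are
unlikely to collide, and the connector can be located afterwards at little
cost.

\section{The proof completed}

Fix linearly independent vectors $u_1,\dots,u_d$ in the support of $J$.
Coordinates always refer to this basis of $\mathbb{Q}^d$. For
$I\subset\{1,\dots,d\}$, let $H_I$ be the group generated by the $u_i$ with
$i\in I$, and let $\pi_I:\Zd\to\Zd/H_I$ be the quotient map. We write $\pi_j$
for $\pi_{\{j\}}$, and call the cosets of $\Z u_j$ the \emph{$j$-rows}. The
class $\pi_Ix$ determines the coordinates of $x$ outside $I$. The
Loomis--Whitney inequality \cite{LW49} therefore gives, for disjoint sets
$I_1,\dots,I_r$ and finite $U\subset\Zd$,
\begin{equation}
\label{LW}
 |U|^{r-1}\le\prod_{a=1}^r|\pi_{I_a}U|.
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:basic}]
(i) Let $b_nz^n$ be the total weight of the $n$-bond clusters modulo
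translation, so that $b_n\le t_n\le(n+1)b_n$. Every cluster containing $0$ is
the image of a rooted plane tree under a map that is bijective on edges. Hence
$t_n\le(4|J|)^n$.

Given clusters $A$ and $B$, translate $B$ so that its lexicographically first
vertex is $u_1$ plus the last vertex of $A$, and join these vertices by a bond.
The result determines $A$ and $B$ once $\|A\|$ is known, so
$J(u_1)b_nb_m\le b_{n+m+1}$. It follows that $\tau$ exists and that
$b_n\le C\tau^n$. Thus the $n$-bond clusters contribute at most
$C(n+1)^m\ee^{-\eps n}$ to $\chi_m$, which gives the remaining claims.

(ii) We have $z\chi_m'=\sum_{[T]}\|T\|\,|T|^mw(T)$. The lower bound holds
because $\|T\|\ge|T|/2$ unless $|T|=1$. For the upper bound, note that $T$ has
fewer than $|T|$ bridges. Deleting any other bond leaves a cluster with the
same vertices, so the other bonds contribute at most $z|J|\chi_{m+1}$.

(iii) Start with the three paths, and add the remaining bonds one at a time,
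each to a part that it touches.

(iv) Let $\tilde\chi$ be the contribution to $\chi$ from clusters with at most
$n$ bonds. The proofs of (ii) and (iii) give $z\tilde\chi'\le C\tilde\chi^3$
for $z\le2z_c$, uniformly in $n$. So for $z<z_c<z'\le2z_c$,
\[
 \tilde\chi(z)^{-2}\le\tilde\chi(z')^{-2}+C\log(z'/z).
\]
Now let $n\to\infty$, so that $\tilde\chi(z')\to\infty$, and then let
$z'\downarrow z_c$.
\end{proof}

Let $k=60000$, and fix disjoint subsets $I_1,\dots,I_{16}$ of $\{1,\dots,d\}$,
each with $k+1$ elements. Let $I$ be one of them. Two vertices are
\emph{congruent} if their difference lies in the group $H_I^0$ generated by the
vectors $u_i-u_{i'}$ with $i,i'\in I$. A bond of a cluster $T$ is \emph{free}
if it is a bridge of the form $\{p,p+u_i\}$ with $i\in I$, and no vertex on one
side of it is congruent to a vertex on the other side. Let $f_T(x,y)$ be the
number of free bonds that separate $x$ from $y$. This function obeys the
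triangle inequality.

The free bonds can all be \emph{turned} independently. Assign to each of them
a new direction $u_i$, $i\in I$, without changing which endpoint plays the role
of $p$. Then reassemble $T$ by translating the components that lie between the
free bonds. If one vertex is held fixed, every vertex moves by an element of
$H_I^0$. Vertices in different components are separated by a free bond, so they
are incongruent and remain distinct. The result is therefore a cluster with the
same underlying graph and the same free bonds.

Consider clusters with at least one marked vertex, modulo translation. Turning
partitions them into \emph{turning classes}. A free bond is identified by the
congruence classes of its endpoints relative to the first mark, so different
assignments of directions give different members of a class. Thus, if a member
of a class is chosen with probability proportional to its weight, the
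directions of the free bonds are independent, and $u_i$ has probability
proportional to $J(u_i)$.

\begin{lemma}
\label{lem:turn}
Let $T$ be chosen in this way from a turning class, and let $x,y$ be vertices
of the underlying graph with $f_T(x,y)\ge M\ge1$. Then, for every $j$, the
probability that $y-x$ lies in a given $j$-row is at most $CM^{-k/2}$.
\end{lemma}

\begin{proof}
A path from $x$ to $y$ crosses at least $M/2$ free bonds in the same sense.
Condition on the directions of all other free bonds. Then
$y-x=v\pm\sum_{i\in I}X_iu_i$, where $v$ is fixed and $(X_i)$ is multinomial
with $k+1$ cells and at least $M/2$ trials. Since $H_I^0\cap\Z u_j=\{0\}$, the
row of $y-x$ determines $(X_i)$. By Stirling's formula, each value of $(X_i)$
has probability at most $CM^{-k/2}$.
\end{proof}

We must now show that free bonds are plentiful. Let $A-B$ denote the difference
set of the vertex sets of $A$ and $B$, so that $|A-B|$ is the number of
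translates of $B$ that meet $A$. Define
\begin{equation}
 D=\sum_{[A],[B]}w(A)w(B)\,|A|\,|B|\,|A-B|.
\end{equation}

\begin{lemma}
\label{lem:D}
$D\ge c\,\chi\,(\chi_3/\chi)^{1/4}$.
\end{lemma}

\begin{proof}
Put the measure $\mu(A)=|A|w(A)$ on the clusters that contain $0$. Let
$K(A,B)$ be the indicator that $A$ and $B$ are bond-disjoint and that
$A\cup B$ is a cluster, and let $L=\sum_{A,B}\mu(A)\mu(B)K(A,B)$. The sum
$\chi_3$ counts clusters with three marked vertices. We translate a centre of
the marks to the origin and apply Lemma~\ref{lem:basic}(iii), to obtain
\begin{equation}
\label{finner}
 \chi_3\le\sum_{A_1,A_2,A_3}K(A_1,A_2)K(A_2,A_3)K(A_3,A_1)\prod_{i}\mu(A_i)
 \le L^{3/2}.
\end{equation}
The last step follows from two applications of the Cauchy--Schwarz inequality;
it is a case of Finner's inequality \cite{Finn92}.

Next we show that $L\le CD$. The sum $D$ counts intersecting pairs of clusters,
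modulo simultaneous translation. For trees, a pair with $K(A,B)=1$ has the
origin as its only common vertex. The pair is thus determined by its
translation class, and $L\le D$. For animals, add the bond $\{0,u_1\}$ to each
of $A,B$ that lacks it. The new pair has exactly one common bond, and this
locates the origin. The map is at most nine to one, and reduces $\mu(A)\mu(B)$
by at most a constant factor. Hence $L\le CD$, and \eqref{finner} gives
$D^3\ge c\chi_3^2$.

Finally, $|A-B|\ge|A|$ gives $D\ge\chi g$, and $g\ge\chi^2/\chi_3$ by the
Cauchy--Schwarz inequality. Therefore $D^4\ge c\chi_3\chi^3$.
\end{proof}

Given $I$, $M$ and $s$, a \emph{connector} is a triple $(\Theta,y_1,y_2)$,
modulo translation, where $\Theta$ is a cluster containing $y_1$ and $y_2$, and
\[
 |\Theta|\le s,\qquad f_\Theta(y_1,y_2)\ge3M.
\]
The set of connectors is a union of turning classes. Let $W$ denote its total
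weight.

\begin{lemma}
\label{lem:conn}
For all sufficiently small $\eps$, there exist $I\in\{I_1,\dots,I_{16}\}$, an
integer $M\ge\eps^{-1/4500}$, and $s\le\eps^{-1/60}$, such that $W\ge1/s$.
\end{lemma}

\begin{proof}
Let $\delta=\eps^{1/500}$. By Lemma~\ref{lem:basic}(i,iv),
$\log\chi(z_c\ee^{-\eta})$ increases by at least $\frac12\log\delta^{-1}-C$ as
$\eta$ decreases from $\delta$ to $\delta^7$. By Lemma~\ref{lem:basic}(ii),
there is therefore an $\eta\in[\delta^7,\delta]$ at which
$\chi_3/\chi\ge c/\eta$. We take
\[
 s=N(\eta),\qquad M=\lceil\eta^{-1/9}\rceil.
\]
These obey the stated bounds, since $7/500<1/60$. As $\eta\ge\eps$ and weights
increase with $z$, it suffices to prove $W\ge1/s$ at $z_c\ee^{-\eta}$. All
weights in the rest of this proof are evaluated there.

By Lemma~\ref{lem:D}, $D\ge c\chi\eta^{-1/4}$. Since $|A-B|\le|A||B|$, the
pairs in which one cluster has more than $s$ vertices contribute $o(\chi)$ to
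$D$. For every other pair, \eqref{LW} gives
\[
 \max_a|\pi_{I_a}(A-B)|\ge|A-B|^{15/16}\ge s^{-1/8}|A-B|.
\]
Hence we can choose $I$ so that
\begin{equation}
\label{F}
 \sum_{[A],[B]}w(A)w(B)\,|A|\,|B|\,|\pi_I(A-B)|
 \ge c\chi\eta^{-1/4}s^{-1/8}.
\end{equation}

Fix $i\in I$, and let $h(x)$ be the sum of the coordinates of $x$ that are
indexed by $I$. For each coset of $H_I$ that meets $A-B$, choose $p\in A$ and
$q\in B$ with $p-q$ in the coset and $h(p-q)$ maximal. Let $B'=B+p-q+u_i$. No
vertex of $A$ is congruent to a vertex of $B'$, since such a pair would give an
element of $A-B$ in the same coset with a larger value of $h$. Thus $A$, $B'$
and the bond $\{p,p+u_i\}$ form a cluster $T$ in which this bond is free. From
$T$ and the bond we recover $[A]$, $[B]$ and the coset. The bond separates
$|A||B|$ pairs of vertices, so \eqref{F} implies that
\[
 \sum_{[T]}w(T)\sum_{x,y\in T}f_T(x,y)
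 \ge c\chi\,\eta^{-1/8}(\log\eta^{-1})^{-1/4}.
\]
The terms with $f_T(x,y)<3M$ contribute at most $3M\chi$, and those with
$|T|>s$ contribute $o(1)$. So the connectors contribute at least $1$ when
$\eps$ is small. Each of them has $f_T(x,y)\le s$, and hence $W\ge1/s$.
\end{proof}

From now on, $I$, $M$ and $s$ are those given by Lemma~\ref{lem:conn}. Since
$k/9000=20/3$, the probability in Lemma~\ref{lem:turn} is at most
$\eps^{13/2}$ when $\eps$ is small.

Fix a direction $j$, and refer to $j$-rows simply as rows. A \emph{piece} is a
triple $(A,x,\rho)$, modulo translation, where $A$ is a cluster with
$|A|\le N$, $x$ is a vertex of $A$, and $\rho$ is a row that meets $A$. The
total weight of the pieces is
\begin{equation}
 P_j=\sum_{[A]:\,|A|\le N}w(A)\,|A|\,|\pi_jA|.
\end{equation}
To \emph{attach} a piece at a vertex $y$ of a connector $\Theta$, first
translate it so that $y\in\rho$. Then slide it in the direction $u_j$ to one
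step beyond the last position at which it meets $\Theta$. It is now disjoint
from $\Theta$, and there is a $p\in\Theta$ with $p+u_j\in A$. Take the
lexicographically first such $p$, and add the bond $\{p,p+u_j\}$. The set of
rows met by the attached piece depends only on the piece and on the row of $y$.

\begin{proof}[Proof of \eqref{rough1}]
By \eqref{LW}, $\max_j|\pi_jA|\ge N^{-1/d}|A|$ when $|A|\le N$. By
Lemma~\ref{lem:basic}(i), we can thus choose $j$ with $P_j\ge cN^{-1/d}\chi$.

For a connector $(\Theta,y_1,y_2)$, let $y_3$ be the far endpoint of the $M$th
free bond on the way from $y_1$ to $y_2$. Any two of $y_1,y_2,y_3$ are
separated by at least $M$ free bonds. Take three pieces $(A_i,x_i,\rho_i)$, and
attach the $i$th at $y_i$ by a bond $e_i$. If $A_i$ and $A_{i'}$ meet a common
row, then $y_i-y_{i'}$ lies in one of at most $N^2$ rows determined by the
pieces. Given the pieces and the turning class of the connector, this happens
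for some $i\ne i'$ with probability at most $3N^2\eps^{13/2}\le\frac12$.
Otherwise the pieces are disjoint, and we obtain a cluster $T$ with marks
$x_1,x_2,x_3$.

Each $(T,x_1,x_2,x_3)$ is obtained at most $s^5$ times. To see this, list the
bridges of $T$ that separate $x_1$ from both $x_2$ and $x_3$, in the order in
which a path from $x_2$ to $x_1$ crosses them. The list contains $e_1$, and all
earlier entries are bridges of $\Theta$. So $e_1$ is among the first $s$
entries. Likewise there are at most $s$ possibilities for each of $e_2$ and
$e_3$. These three bonds determine $\Theta$ and the $A_i$. There are then at
most $s^2$ choices for $y_1,y_2$, and these determine $y_3$ and the rows
$\rho_i$. Therefore
\[
 s^5\chi_3\ge\tfrac12(zJ(u_j))^3\,W\,P_j^3,
\]
and so $\chi_3\ge cs^{-6}N^{-3/d}\chi^3\ge\eps^{1/5}\chi^3$ for small $\eps$.
By Lemma~\ref{lem:basic}(ii,iv), $d(\chi^{-2})/d\eps\ge c\eps^{1/5}$.
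Integration gives \eqref{rough1}.
\end{proof}

For \eqref{rough2} we will have only two marks, so the connector must be
located differently. Let $x,y$ be vertices of a cluster $T$. Deleting the
bridges that separate $x$ from $y$ leaves a sequence of components
$T_0,\dots,T_l$, with $x\in T_0$ and $y\in T_l$. For $a\le b$, the
\emph{segment} $[a,b]$ consists of $T_a,\dots,T_b$ and the bridges between
them. Its \emph{ends} are its first and last vertices on a path from $x$ to
$y$. A segment is \emph{flexible} if, when it is regarded as a cluster on its
own, its ends are separated by at least $M$ free bonds. The triple $(T,x,y)$ is
\emph{loose} if it has a flexible segment.

For every $j$ and every $j$-row $\rho$, we claim that
\begin{equation}
\label{loose}
 \sum_{y\in\rho}\;\sum_{T:\,(T,0,y)\text{ loose}}w(T)\le C\chi^3\eps^{13/2}.
\end{equation}
Indeed, split $T$ into a flexible segment, the part before it, and the part
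after it. Each outer part is either empty, or a cluster with two marks together
with a bridge, so its total weight is at most $1+z|J|\chi$. Given the outer
parts, the difference of the ends of the segment must lie in a prescribed row.
By Lemma~\ref{lem:turn}, the flexible segments with this property have total
weight at most $\chi\eps^{13/2}$. This proves \eqref{loose}.

\begin{proof}[Proof of \eqref{rough2}]
Let
\[
 Q_j=\sum_{A\ni0:\,|A|\le N}w(A)\,|\pi_j(A\cap S)|.
\]
This is the total weight of the pieces $(A,0,\rho)$ for which $\rho$ meets
$A\cap S$. We will prove that, for every $j$,
\begin{equation}
\label{QP}
 Q_jP_j\le Cs^5\chi.
\end{equation}
This suffices. By \eqref{LW}, for sets $U,V$ with at most $N$ elements each,
$\max_j|\pi_jU||\pi_jV|\ge N^{-2/d}|U||V|$. With Lemma~\ref{lem:basic}(i), it
follows that
\[
 \sum_jQ_jP_j\ge\tfrac12N^{-2/d}\chi\Big(\sum_{x\in S}G_z(x)-1\Big).
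\]
So \eqref{QP} gives $\sum_{x\in S}G_z(x)\le1+Cs^5N^{2/d}$. This is at most
$\eps^{-1/10}$ for small $\eps$, because $s^5\le\eps^{-1/12}$.

To prove \eqref{QP}, take a connector $(\Theta,y_1,y_2)$. Attach a piece
$(A_1,x_1,\rho_1)$ counted by $Q_j$ at $y_1$, and an arbitrary piece
$(A_2,x_2,\rho_2)$ at $y_2$. Denote the new bonds by $e_i=\{p_i,p_i+u_j\}$. The
total weight of these choices, without the new bonds, is $WQ_jP_j$. We discard
a choice if any of the following occurs.
\begin{enumerate}
\item[(a)] Some row meets both $A_1$ and $A_2$.
\item[(b)] For $i=1$ or $i=2$, some row that meets $A_i$ contains a vertex
$v\in\Theta$ with $f_\Theta(y_i,v)\ge M$.
\item[(c)] Some row that meets $\Theta$ contains a vertex $v\in A_1$ for which
$(A_1,x_1,v)$ is loose.
\end{enumerate}
Given the pieces and the turning class, Lemma~\ref{lem:turn} shows that (a) or
(b) occurs with probability at most $(N^2+2Ns)\eps^{13/2}\le\frac12$.

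For (c), fix the connector. The row of $y_1-x_1$ meets $S$, so the row of
$v-x_1$ meets $S+(\Theta-y_1)$. This leaves at most $|S|s$ rows for $v-x_1$.
There are at most $N$ choices of $\rho_1$ for each $(A_1,x_1)$. By
\eqref{loose} and \eqref{rough1}, the first pieces for which (c) occurs thus
have total weight at most
\[
 CN|S|s\,\chi^3\eps^{13/2}
 \le C(\log\eps^{-1})^2\,\eps^{13/2-1-3-1/60-9/5}\le1.
\]
The retained choices therefore have total weight at least
$WP_j(\frac12Q_j-1)$. Each gives a cluster $T$ with marks $x_1,x_2$, since (a)
does not occur.

Each $(T,x_1,x_2)$ is obtained at most $s^4$ times. Since (b) does not occur,
$f_\Theta(y_i,p_i)<M$ for $i=1,2$, and hence $f_\Theta(p_1,p_2)\ge M$. So
$\Theta$ is a flexible segment of $(T,x_1,x_2)$. Since (c) does not occur,
$(A_1,x_1,p_1+u_j)$ is not loose, so no flexible segment of $(T,x_1,x_2)$ lies
within $A_1$. Let $b$ be the least index for which some segment $[a,b]$ is
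flexible. Then $b$ is determined by $(T,x_1,x_2)$, and $T_b$ lies in $\Theta$.
As $\Theta$ contains at most $s$ of the components $T_0,\dots,T_l$, there are
at most $s$ possibilities for each of $e_1$ and $e_2$. There are then at most
$s^2$ choices for $y_1,y_2$, and these determine everything else. We conclude
that
\[
 (zJ(u_j))^2\,W\,P_j\big(\tfrac12Q_j-1\big)\le s^4\chi.
\]
Since $W\ge1/s$ and $P_j\le\chi$, this gives \eqref{QP}. The proof of
Proposition~\ref{prop:rough} is complete.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:square}]
Write $G=G_{z_c}$. By \eqref{l43} and Young's inequality, both $G$ and $G*G$
lie in $\ell^2$. Hence $G^{*4}(x)\to0$ as $x\to\infty$. Choose a positive
integer $r$ such that $G^{*4}(ru_1)$ and $G^{*4}(2ru_1)$ are at most
$\frac1{12}$. Let $a_i=iru_1$ for $i=1,2,3$, and let $\Gamma$ be the path from
$a_1$ to $a_3$ with steps $u_1$. Choose a finite set $\Lambda\supset\Gamma$
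such that
\[
 \sum_{b,b'\in\Gamma}\;\sum_{v\notin\Lambda}G(b-v)G(b'-v)\le\tfrac1{12}.
\]
Neither $r$ nor $\Lambda$ depends on $\eps$.

Consider three marked clusters $(A_i,x_i)$ with $a_i,x_i\in A_i$. Their total
weight is $\chi^3$. By Lemma~\ref{lem:basic}(iii), the pairs $(A_i,x_i)$ for
which $A_i$ contains a given vertex $y$ have total weight at most
$\chi\,(G*G)(y-a_i)$. So the triples in which two of the clusters intersect
have total weight at most $\frac14\chi^3$. Call $(A_i,x_i)$ \emph{bad} if, for
some $b,b'\in\Gamma$, there is a centre for $x_i,b,b'$ in $A_i$ that lies
outside $\Lambda$. By the same lemma, the triples with a bad member have total
weight at most $\frac14\chi^3$. We discard both kinds of triple.

Given a remaining triple, take the union of $A_1,A_2,A_3$ and the vertices of
$\Gamma$. Go through the bonds of $\Gamma$ in order, and add each one that
joins two different components. The result is a cluster $T$ in which the added
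bonds are bridges, and $w(T)\ge c\prod_iw(A_i)$.

Every centre $v$ for $x_1,x_2,x_3$ in $T$ lies in $\Lambda$. Otherwise
$v\notin\Gamma$, so $v$ lies in one of the three clusters, say $A_1$. The path
from $v$ to $x_1$ stays in $A_1$, because the added bonds are bridges. The
other two paths each reach $\Gamma$ before they leave $A_1$. This would make
$(A_1,x_1)$ bad.

It follows that at most $|\Lambda|$ translates of a given $(T,x_1,x_2,x_3)$
arise from the construction. Each arises at most $2^{2r}$ times, since the
$A_i$ are determined once the set of added bonds is known. Hence
$\chi_3\ge c\chi^3$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AN84}
M.~Aizenman and C.M.~Newman.
Tree graph inequalities and critical behavior in percolation models.
\emph{J. Stat. Phys.} \textbf{36}:107--143, 1984.

\bibitem{BFG86}
A.~Bovier, J.~Fr\"ohlich and U.~Glaus.
Branched polymers and dimensional reduction.
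In \emph{Critical Phenomena, Random Systems, Gauge Theories} (Les Houches
1984). North-Holland, Amsterdam, 1986.

\bibitem{DMPS26}
H.~Duminil-Copin, A.~Markar, R.~Panis and G.~Slade.
A random walk approach to high-dimensional critical phenomena.
Preprint, arXiv:2605.21438, 2026.

\bibitem{Finn92}
H.~Finner.
A generalization of H\"older's inequality and some probability inequalities.
\emph{Ann. Probab.} \textbf{20}:1893--1901, 1992.

\bibitem{FH21}
R.~Fitzner and R.~van der Hofstad.
NoBLE for lattice trees and lattice animals.
\emph{J. Stat. Phys.} \textbf{185}:13, 2021. arXiv:1905.02785.

\bibitem{HS90}
T.~Hara and G.~Slade.
On the upper critical dimension of lattice trees and lattice animals.
\emph{J. Stat. Phys.} \textbf{59}:1469--1510, 1990.

\bibitem{HS92}
T.~Hara and G.~Slade.
The number and size of branched polymers in high dimensions.
\emph{J. Stat. Phys.} \textbf{67}:1009--1038, 1992.

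\bibitem{LW49}
L.H.~Loomis and H.~Whitney.
An inequality related to the isoperimetric inequality.
\emph{Bull. Amer. Math. Soc.} \textbf{55}:961--962, 1949.

\bibitem{LI79}
T.C.~Lubensky and J.~Isaacson.
Statistics of lattice animals and dilute branched polymers.
\emph{Phys. Rev. A} \textbf{20}:2130--2146, 1979.

\bibitem{Madr95}
N.~Madras.
A rigorous bound on the critical exponent for the number of lattice trees,
animals, and polygons.
\emph{J. Stat. Phys.} \textbf{78}:681--699, 1995.

\bibitem{MS11}
Y.~Mej\'ia Miranda and G.~Slade.
The growth constants of lattice trees and lattice animals in high dimensions.
\emph{Electron. Commun. Probab.} \textbf{16}:129--136, 2011. arXiv:1102.3682.

\bibitem{OAI26}
OpenAI.
Nonuniqueness of percolation on nonamenable quasi-transitive graphs.
Preprint, \url{https://github.com/openai/math}, September 2026.

\bibitem{TH87}
H.~Tasaki and T.~Hara.
Critical behavior in a system of branched polymers.
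\emph{Prog. Theor. Phys. Suppl.} \textbf{92}:14--25, 1987.

\end{thebibliography}

\end{document}
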